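\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage[bottom=3cm, top=3cm, left=2cm, right=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,lmodern,framed,changepage,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sch}{\mathscr{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tz}{\widetilde{\zeta}}
\newcommand{\tJ}{\widetilde{J}}
\newenvironment{st}[1]{\begin{leftbar}\noindent\textbf{#1.}}{\end{leftbar}}

\title{\textbf{Inelasticity of soliton collisions for the 1D Schrödinger equation with a smooth non-cubic non-linearity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
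\maketitle

\begin{adjustwidth}{80pt}{80pt}
\small{\textsc{Abstract.} We study collisions of stable solitary waves for the equation $i\partial_t\psi+\partial_x^2\psi+f(|\psi|^2)\psi=0$ on the line, where $f$ is smooth and has a non-zero Taylor coefficient of order at least two at the origin. We show that the linearized problem around such a wave is never reflectionless. We deduce that, for any number of waves of any sizes and for almost all relative speeds (all but countably many for two waves), the collision ejects mass at arbitrarily large speeds. The outgoing state is therefore not a multi-soliton. This covers the cubic-quintic equation, and shows that the cubic non-linearity is the only analytic one whose collisions are elastic.}
\end{adjustwidth}

\bigskip

This paper is about the collisions of solitary waves of the equation
\begin{equation}\label{NLS}
i\partial_t\psi+\partial_x^2\psi+f(|\psi|^2)\psi=0,\qquad (t,x)\in\R\times\R,
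\end{equation}
where $f$ is real-valued. The choice $f(s)=s$ gives the cubic equation, which is completely integrable \cite{ZS}. The choice $f(s)=s-g(s)$ with $g(s)=o(s)$ gives the near-cubic equations, which include the cubic-quintic and saturable models of non-linear optics. For smooth $f$, equation \eqref{NLS} is locally well-posed in $H^1(\R)$. All its solutions are global and bounded in $H^1$ when $\int_0^sf\leqslant C(s+s^p)$ for some $p\in(1,3)$, see \cite{Ca}.

A standing wave $e^{i\omega t}\phi_\omega(x)$ solves \eqref{NLS} when
\begin{equation}\label{eqphi}
\phi_\omega''=\omega\phi_\omega-f(\phi_\omega^2)\phi_\omega .
\end{equation}
We make one hypothesis on the non-linearity and one on the frequency $\omega>0$:
\[
\begin{array}{rl}
(H_1)& f\in\mathscr C^\infty([0,+\infty)),\quad f(0)=0,\quad\text{and } f^{(n)}(0)\neq0\text{ for some }n\geqslant2;\\[6pt]
(H_2)& \text{\eqref{eqphi} has an even positive solution }\phi_\omega\in H^1(\R),\text{ and }\frac{d}{d\omega}\|\phi_\omega\|^2>0 .
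\end{array}
\]
Hypothesis $(H_1)$ says that the Taylor series of $f$ is not that of a cubic equation. Hypothesis $(H_2)$ is the usual condition for orbital stability \cite{We2}. Let $N\geqslant2$ and let $\omega_1,\dots,\omega_N$ satisfy $(H_2)$. Given real numbers $\beta_1>\dots>\beta_N$, $\sigma_j$ and $\gamma_j$, we set
\[
R_j=e^{i\theta_j}\phi_{\omega_j}(y_j),\qquad y_j=x-2\beta_jt-\sigma_j,\qquad \theta_j=\beta_jx+(\omega_j-\beta_j^2)t+\gamma_j .
\]
Each $R_j$ solves \eqref{NLS}, and for $t\ll0$ these waves are ordered from left to right. Their relative speeds are given by
\[
b=(b_1,\dots,b_{N-1})\in(0,+\infty)^{N-1},\qquad b_j=\beta_j-\beta_{j+1}.
\]
The following statement is essentially known (see \cite{MM06}, \cite{CL}, \cite{CF}). It is proved again in section 3.3.

\begin{st}{Proposition 1}
There is a unique $H^1$ solution $\psi$ of \eqref{NLS}, defined for $t\ll 0$, such that $\|\psi(t)-\sum_jR_j(t)\|_{H^1}=O(e^{ct})$ as $t\to-\infty$ for some $c>0$. We call it the \emph{incoming multi-soliton}.
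\end{st}

For the cubic equation, $\psi$ is again a sum of solitary waves as $t\to+\infty$: collisions are elastic. This is believed to be a privilege of integrable equations. For a single wave, the effect of leaving the cubic case is now well documented. Martel \cite{Ma1}, \cite{Ma2} and Rialland \cite{Ri} proved that small solitary waves of many near-cubic equations are asymptotically stable in the energy space, whereas the cubic ones are not. Here we address the corresponding question for several waves.

Inelasticity was established by Martel and Merle for the quartic gKdV equation, when one soliton is much smaller than the other \cite{MM11a} or when the speeds are close \cite{MM11b}, \cite{MM15}, and for the energy-critical wave equation in dimension five \cite{MM18}. Muñoz \cite{Mu} treated gKdV equations with a general non-linearity, for small solitons of very different sizes. For \eqref{NLS}, Perelman \cite{Pe} showed that a small soliton which hits a large one splits in general into two waves, on a long but finite time interval. Moutinho \cite{Mo} showed that slow collisions of two opposite solitons are almost elastic. We do not know of a published result that excludes an exactly elastic collision for \eqref{NLS} with a smooth non-linearity, even in a perturbative regime.

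Our first result concerns the linearization of \eqref{NLS} around $\phi=\phi_\omega$. Put
\[
W_1=f(\phi^2)+\phi^2f'(\phi^2),\qquad W_2=\phi^2f'(\phi^2),\qquad \cQ=\{\zeta\in\C:\ \re\zeta>0,\ \im\zeta<0\}.
\]
For $\zeta\in\cQ$, let $\lambda=i(\zeta^2-\omega)$ and let $\tz$ be the square root of $2\omega-\zeta^2$ with positive real part. The function $e^{\lambda t}A+e^{\bar\lambda t}\overline B$ solves the linearized equation when
\begin{equation}\label{sys}
\left\{\begin{array}{l}A''-\zeta^2A+W_1A+W_2B=0,\\[2pt] B''-\tz^{\,2}B+W_1B+W_2A=0.\end{array}\right.
\end{equation}
A wave $e^{\zeta y}$ in the first component, sent from $y=+\infty$, produces a reflected wave $\cR(\zeta)e^{-\zeta y}$ and a transmitted wave $\cT(\zeta)e^{\zeta y}$. The precise definition is given in section 1.3. The functions $\cR$ and $\cT$ are holomorphic in $\cQ$ outside a discrete set, and $\cR\equiv0$ for the cubic equation.

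\begin{st}{Theorem 1}
Under $(H_1)$ and $(H_2)$, neither $\cR$ nor $\cT$ vanishes identically.
\end{st}

Our main result is the following.

\begin{st}{Theorem 2}
Let $f$ satisfy $(H_1)$, let $N\geqslant2$, and let $\omega_1,\dots,\omega_N$ satisfy $(H_2)$. There is a meagre set $\mathcal B\subset(0,+\infty)^{N-1}$ of measure zero, which is countable if $N=2$, with the following property. Let $b\notin\mathcal B$ and let the $\sigma_j$, $\gamma_j$ be arbitrary. If the incoming multi-soliton $\psi$ is global and bounded in $H^1$, then for every $V>0$,
\[
\liminf_{t\to+\infty}\int_{x>Vt}|\psi(t,x)|^2\,dx>0\qquad\text{and}\qquad\liminf_{t\to+\infty}\int_{x<-Vt}|\psi(t,x)|^2\,dx>0 .
\]
\end{st}

\begin{st}{Corollary 1}
For $b\notin\mathcal B$, the solution $\psi$ does not converge in $H^1$, as $t\to+\infty$, to a finite sum of solitary waves, whatever their number and their parameters. More generally, if $\psi$ is global and bounded in $H^1$, there is no sequence $t_n\to+\infty$ such that
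\[
\Big\|\psi(t_n)-\sum_{l=1}^M\varphi_{l,n}(\cdot-x_{l,n})\Big\|\longrightarrow0,
\]
with $M$ fixed, $x_{l,n}\in\R$, and $|\varphi_{l,n}|$ in a fixed compact subset of $L^2(\R)$.
\end{st}

\begin{st}{Corollary 2}
Let $f$ be real-analytic on $[0,+\infty)$ with $f(0)=0$, and let $\omega_1,\omega_2$ satisfy $(H_2)$. The collision of two solitary waves with these frequencies is elastic for uncountably many relative speeds if and only if \eqref{NLS} is a cubic equation.
\end{st}

\textit{Remarks.}
\begin{itemize}
\item Nothing is assumed to be small or large. The frequencies may be equal, and internal modes and resonances are allowed.
\item Let $N=2$, $k_j=\sqrt{\omega_j}$, $k_*=\min k_j$ and $b>\max k_j$. The proof shows that $b$ can be exceptional only if one of the numbers $\cR_j(k_*-inb)$ or $\cT_j(k_*-inb)$, with $j\in\{1,2\}$ and $n\geqslant1$, is zero. We do not know whether $\mathcal B$ can always be taken empty.
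\item We only treat the incoming solution of Proposition 1. Under suitable assumptions on $f$, it is the only one that converges faster than a large power of $1/|t|$, see \cite{CF}. Non-linearities that are not smooth at the origin, such as $g(s)=s^\sigma$ with $\sigma\notin\mathbb N$, are not covered.
\end{itemize}

The hypotheses are easy to check. For $f(s)=s-s^2$, one has $\|\phi_\omega\|^2=\sqrt3\,\operatorname{artanh}\sqrt{16\omega/3}$, so $(H_2)$ holds on the whole range of existence $0<\omega<3/16$. All solutions are bounded, so Theorem 2 applies to any collection of solitary waves. For $f(s)=s+s^2$, one has $\|\phi_\omega\|^2=\sqrt3\,\arctan\sqrt{16\omega/3}$, and $(H_2)$ holds for all $\omega>0$. If $f(s)=s-g(s)$, with $g$ smooth, $g(0)=g'(0)=0$ and $g$ not flat at $0$, then $(H_1)$ holds, and $(H_2)$ holds for small $\omega$ by \cite[Lemma 5]{Ri}. This includes $f(s)=s/(1+s)$. Unlike in \cite{Ri}, the sign of $g$ plays no role.

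We never describe the collision itself. Long before it, the exponential tail of the smallest soliton is a linear wave with a complex frequency, and it bounces between two solitons as between two approaching mirrors. Each bounce increases its speed and preserves its rate of decay in space. By Theorem 1, infinitely many such waves leak out of the group of solitons, all with the same rate of decay (sections 3.1 to 3.4). On the other hand, if no mass travels faster than some speed $V$ as $t\to+\infty$, then only finitely many waves with a bounded rate of decay can be present (sections 3.5 to 3.7). Theorem 1 is proved in section 2.

Several ingredients come from earlier work. Detecting inelasticity in the tail of a multi-soliton is an idea of Martel and Merle \cite{MM15}, \cite{MM18}. The scattering coefficients of the linearized operator, at real frequencies, govern the splitting found in \cite{Pe}. The pole used in section 2 is a redundant pole in the sense of \cite{MaST}, and that section also relies on a theorem of Collot, Germain and Pacherie \cite{CGP}. Section 3.2 follows the usual scheme for polyhomogeneous expansions \cite{Me}. The maximization in section 3.5 is in the spirit of \cite{Gr}, and section 3.6 uses the incoming and outgoing decomposition of \cite{En}.

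We write $\|\cdot\|$ for the $L^2$ norm and $\langle u,v\rangle=\re\int u\bar v$. We set
\[
\Sch=i\partial_t+\partial_x^2,\qquad h(z)=f(|z|^2)z,\qquad F(s)=\int_0^sf,\qquad f_m=\frac{f^{(m)}(0)}{m!},
\]
and $h'$ is the real differential of $h$. We fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,+\infty)$. The letters $C$ and $c$ stand for positive constants that may vary.

\section{Preliminaries}

In sections 1 and 2, $\omega$ satisfies $(H_2)$, and we write $\phi=\phi_\omega$ and $k=\sqrt\omega$.

\subsection{Solitary waves}

A smooth function $A$ \emph{has an expansion} at $+\infty$, written $A\sim\sum_\mu P_\mu(y)e^{-\mu y}$, if the following holds. The $P_\mu$ are polynomials. For every real $a$, finitely many exponents $\mu\in\C$ satisfy $\re\mu\leqslant a$, and $A-\sum_{\re\mu\leqslant a}P_\mu e^{-\mu y}$ is $O(e^{-ay})$ together with its derivatives. Expansions are unique and can be multiplied. Expansions at $-\infty$ are defined symmetrically.

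We have $\phi'<0$ on $(0,+\infty)$. There, $s=\phi^2$ satisfies $s'=-2s\sqrt{\omega-F(s)/s}$, so that $e^{-2ky}=s\,e^{\varphi(s)}$ with $\varphi$ smooth near $0$. Inverting this relation gives
\begin{equation}\label{expphi}
\phi\sim\sum_{m\geqslant0}q_me^{-(2m+1)ky},\qquad q_0>0 .
\end{equation}
By \eqref{eqphi}, $q_m$ only depends on $k$, $q_0$ and $f_1,\dots,f_m$. Any smooth function of $\phi$ has an expansion, which is obtained from its Taylor series at $0$. In particular $W_1$ and $W_2$ have expansions in the powers $e^{-2mky}$, $m\geqslant1$.

\begin{st}{Lemma 1}
Let $M$ be a constant matrix. Let $K$ and $Z$ have expansions at $+\infty$, the exponents of $K$ having positive real parts. Then every solution of $X'=(M+K)X+Z$ has an expansion. If $Z=0$ and $X\neq0$, this expansion is not zero.
\end{st}

\textit{Proof.} Grönwall's lemma gives $|X|\leqslant Ce^{Cy}$, and also $|X|\geqslant ce^{-Cy}$ if $Z=0$ and $X\neq0$. Let $2\delta>0$ be smaller than the real parts of the exponents of $K$. Suppose that $X$ is a finite sum of functions $P_\mu e^{-\mu y}$ up to $O(e^{-ay})$. Then $X'-MX=KX+Z$ is such a sum up to $O(e^{-(a+2\delta)y})$. By the variation of constants, $X$ is such a sum up to $O(e^{-(a+\delta)y})$. We iterate, and estimate the derivatives with the equation. \hfill\qedsymbol

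\subsection{Linearized equation}

The linearization of \eqref{NLS} around $e^{i\omega t}\phi$ is
\begin{equation}\label{lin}
i\partial_tu+\partial_y^2u-\omega u+W_1u+W_2\bar u=0 .
\end{equation}
Let $L_\pm=-\partial_y^2+\omega-W_1\mp W_2$. Equation \eqref{lin} conserves $\mathcal H_\omega(u)=\langle L_+\re u,\re u\rangle+\langle L_-\im u,\im u\rangle$. The vector
\[
a_\omega(u)=\big(\langle u,\phi\rangle,\ \langle u,y\phi\rangle,\ \langle u,i\partial_\omega\phi\rangle,\ \langle u,i\phi'\rangle\big)
\]
satisfies $\dot a_\omega=\mathcal Na_\omega$ for a constant matrix with $\mathcal N^2=0$. Under $(H_2)$, Weinstein's coercivity estimate \cite{We1}, \cite{We2} reads
\begin{equation}\label{coer}
\|u\|_{H^1}^2\leqslant C\mathcal H_\omega(u)+C|a_\omega(u)|^2\qquad\text{for all }u\in H^1(\R).
\end{equation}

\begin{st}{Lemma 2}
For $\zeta\in\cQ$, the left-hand side of \eqref{sys} is an isomorphism from $H^2(\R)^2$ onto $L^2(\R)^2$.
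\end{st}

\textit{Proof.} This operator is a compact perturbation of an isomorphism, so it is enough to prove injectivity. Let $(A,B)$ be in the kernel. Since $\re\lambda>0$, the solution $u=e^{\lambda t}A+e^{\bar\lambda t}\overline B$ of \eqref{lin} tends to $0$ as $t\to-\infty$. Hence $\mathcal H_\omega(u)=0$ and $a_\omega(u)=0$, and $u=0$ by \eqref{coer}. The same holds for $(iA,iB)$, so $A=B=0$. \hfill\qedsymbol

\subsection{Jost solutions}

We look for solutions of \eqref{sys} with the following expansions at $+\infty$:
\[
J_\pm\sim e^{\pm\zeta y}\Big(\binom10+\sum_{m\geqslant1}c_m^\pm e^{-2mky}\Big),\qquad
\tJ_\pm\sim e^{\pm\tz y}\Big(\binom01+\sum_{m\geqslant1}\widetilde c_m^{\,\pm}e^{-2mky}\Big).
\]
If $\nu\in\{\pm\zeta,\pm\tz\}$ is the leading exponent, the two components of the $m$-th coefficient are obtained from the previous coefficients after a division by
\begin{equation}\label{denom}
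(\nu-2mk)^2-\zeta^2\qquad\text{and}\qquad(\nu-2mk)^2-\tz^{\,2}.
\end{equation}
For $\zeta\in\cQ$ we have $\im\zeta<0<\im\tz$. Thus these numbers can vanish only if $\zeta+\tz=2mk$, that is, on the discrete set $\mathcal D=\{mk-ik\sqrt{m^2-1}:m\geqslant2\}$. Outside $\mathcal D$, the four series exist and have no exponent in common.

Truncate one of these series at a high order. The error in \eqref{sys} then decays at an arbitrarily large exponential rate, locally uniformly in $\zeta$, and it is removed by solving a Volterra equation from $+\infty$. This gives solutions $J_\pm$, $\tJ_\pm$ which are holomorphic in $\zeta$ as long as the numbers \eqref{denom} do not vanish. By Lemma 1 they are determined by their expansions, and they form a basis.

Write $J^\vee(y)=J(-y)$. The solutions that decay at $+\infty$ are spanned by $J_-$ and $\tJ_-$, and those that decay at $-\infty$ by $J_-^\vee$ and $\tJ_-^\vee$. By Lemma 2, these four solutions are independent. Hence, for $\zeta\in\cQ\setminus\mathcal D$, there is a unique solution of the form
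\begin{equation}\label{scat}
\mathcal J_\zeta=J_++\cR J_-+\widetilde\cR\,\tJ_-=\cT J_-^\vee+\widetilde\cT\,\tJ_-^\vee .
\end{equation}
This defines $\cR$ and $\cT$. They are holomorphic on the connected set $\cQ\setminus\mathcal D$, which contains $\cQ\cap\{\re\zeta<2k\}$.

\section{Non-existence of reflectionless solitary waves}

We prove Theorem 1. Let $n\geqslant2$ be the smallest integer in $(H_1)$. The point $\zeta=nk$ lies on the boundary of $\cQ$. The function $\tz$ extends holomorphically near it, with the value $i\xi$, where $\xi=k\sqrt{n^2-2}>0$. At this point the numbers \eqref{denom} do not vanish for $\nu=-\zeta$ and $\nu=-\tz$, so $J_-$ and $\tJ_-$ extend holomorphically. For $\nu=\zeta$, the only one that vanishes is $(\zeta-2nk)^2-\zeta^2=4nk(nk-\zeta)$. Thus $J_+$ has at most a simple pole.

\begin{st}{Lemma 3}
The residue of $J_+$ at $\zeta=nk$ is $\dfrac{(n+1)f_nq_0^{2n}}{4nk}\,J_-$.
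\end{st}

\textit{Proof.} We compare with the cubic equation having the same $f_1$, $k$ and $q_0$. For any sign of $f_1$, its profile for large $y$ is
\[
\phi^{c}=\frac{q_0e^{-ky}}{1+f_1q_0^2e^{-2ky}/(8k^2)} .
\]
Let $p=(\phi^c)'/\phi^c$ and $v=f_1(\phi^c)^2/2$. Then $p'=-v$, $p^2=\omega-v$, $v'=2pv$, and the cubic potentials are $W_1=4v$, $W_2=2v$. Substituting in \eqref{sys}, we check that
\[
J_+^c=\frac{e^{\zeta y}}{(\zeta-k)^2}\binom{(\zeta+p)^2}{-v},
\]
a classical formula \cite{Ka}. Its coefficients have no pole at $\zeta=nk$.

Since $f_2=\dots=f_{n-1}=0$, the expansions of $W_1$ and $W_2$ coincide with the cubic ones before the order $e^{-2nky}$. At that order, $W_1$ has the extra coefficient $(n+1)f_nq_0^{2n}$. So the coefficients $c_m^+$ with $m<n$ are the cubic ones, and the first component of $c_n^+$ exceeds the cubic one by
\[
\frac{(n+1)f_nq_0^{2n}}{4nk(\zeta-nk)} .
\]
The second component of $c_n^+$ has no pole. The residue of $J_+$ is therefore a solution of \eqref{sys} whose expansion is a series in $e^{-(n+2m)ky}$, $m\geqslant0$, with the same leading term as the function in the statement. The recursion and Lemma 1 show that the two are equal. \hfill\qedsymbol

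\textit{Proof of Theorem 1.} Suppose that $\cR\equiv0$. By \eqref{scat}, the solutions $J_+$, $\tJ_-$, $J_-^\vee$, $\tJ_-^\vee$ are dependent for all $\zeta\in\cQ\setminus\mathcal D$. We multiply the determinant of their Cauchy data by $\zeta-nk$ and let $\zeta\to nk$. By Lemma 3, at $\zeta=nk$ there is a non-zero solution
\[
(A,B)=\alpha J_-+\widetilde\alpha\tJ_-=\alpha'J_-^\vee+\widetilde\alpha'\tJ_-^\vee .
\]
At this point the system \eqref{sys} has real coefficients, so $\im(\overline AA'+\overline BB')$ is constant. Its limits at $+\infty$ and $-\infty$ are $-\xi|\widetilde\alpha|^2$ and $\xi|\widetilde\alpha'|^2$. Hence $\widetilde\alpha=\widetilde\alpha'=0$, and $(A,B)\in L^2$.

Now \cite[Theorem 1.1]{CGP} states the following. If $f$ is $\mathscr C^1$, $f(0)=0$, and $\phi$ is an even, positive, exponentially decaying solution of \eqref{eqphi} with $\phi'<0$ on $(0,+\infty)$, then \eqref{sys} has no non-zero $L^2$ solution when $\zeta^2-\omega$ is real and $|\zeta^2-\omega|\geqslant\omega$. Here $\zeta^2-\omega=(n^2-1)\omega$, which is a contradiction.

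For $\cT$, take $\zeta=k/2-i\tau$ with $\tau\to+\infty$, so that $\re\tz\to+\infty$. Consider the system
\[
A=e^{\zeta y}+\frac{e^{-\zeta|\cdot|}}{2\zeta}*(W_1A+W_2B),\qquad B=\frac{e^{-\tz|\cdot|}}{2\tz}*(W_1B+W_2A).
\]
In the space $e^{k|y|/2}L^\infty$, the integral operator has norm $O(1/\tau)$, since $|W_1|+|W_2|\leqslant Ce^{-2k|y|}$. The solution differs from $(e^{\zeta y},0)$ by a function that decays at both ends, so it is $\mathcal J_\zeta$. Therefore
\[
\cT=\lim_{y\to-\infty}e^{-\zeta y}A=1+\frac1{2\zeta}\int_\R e^{-\zeta y}(W_1A+W_2B)\,dy=1+O(1/\tau).
\]
In particular $\cT\not\equiv0$. \hfill\qedsymbol

\section{Inelasticity}

We now write $\phi_j=\phi_{\omega_j}$, $k_j=\sqrt{\omega_j}$, $k_*=\min k_j$ and $b_*=\min b_j$. The scattering coefficients of $\phi_j$ are $\cR_j$ and $\cT_j$. Two indices $j,l$ are \emph{neighbours} if $|j-l|=1$, and then $b_{jl}=|\beta_j-\beta_l|$.

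\subsection{Exponents}

For $\lambda=0$ or $\re\lambda>0$, let $\zeta_j(\lambda)$ be the square root of $\omega_j-i\lambda$ with positive real part. For neighbours $j,l$, define $\tau_{jl}\lambda$ by
\[
\zeta_l(\tau_{jl}\lambda)=\zeta_j(\lambda)-ib_{jl},\qquad\text{that is,}\qquad\tau_{jl}\lambda=i\big((\zeta_j(\lambda)-ib_{jl})^2-\omega_l\big).
\]
This is the change of frame for a wave that travels from $R_j$ to $R_l$. Note that
\begin{equation}\label{gain}
\re\tau_{jl}\lambda=\re\lambda+2b_{jl}\re\zeta_j(\lambda).
\end{equation}
Let $E_1,\dots,E_N$ be the smallest sets that contain $0$, are stable under addition and conjugation, and satisfy $\tau_{jl}E_j\subset E_l$. A non-zero element of $E_j$ is of at least one of three kinds. It belongs to some $\tau_{lj}E_l$, or its conjugate does, or it is the sum of two non-zero elements of $E_j$.

\begin{st}{Lemma 4}
(i) There is $\kappa>0$ such that $\re\zeta_j\geqslant\kappa$ on $E_j$ for all $j$. Each $E_j$ has finitely many elements in each half-plane $\{\re\lambda\leqslant\Gamma\}$.

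(ii) If $b_*>\max k_j$, one can take $\kappa=k_*$, and $\re\zeta_j(\lambda)>k_*$ for all $\lambda$ of the second or third kind.
\end{st}

\textit{Proof.} Let $\Gamma_0=2k_*b_*$. Choose $\kappa\leqslant k_*$ with $\kappa<b_*$ and $\Gamma_0^2>2\kappa^2\max\omega_j$. In case (ii), $\kappa=k_*$ is allowed. If $\re\lambda>0$ and $a=\re\zeta_j(\lambda)$, then $\im\lambda+\omega_j=a^2-(\re\lambda)^2/(4a^2)$, which increases with $a$. Hence
\[
a\geqslant\kappa\iff-\im\lambda\leqslant p_j(\re\lambda),\qquad\text{where }p_j(s)=\frac{s^2}{4\kappa^2}+\omega_j-\kappa^2,
\]
and likewise with strict inequalities. Let $\Pi_j=\{\re\lambda\geqslant\Gamma_0,\ |\im\lambda|\leqslant p_j(\re\lambda)\}$. This set is stable under conjugation. It is stable under addition, with a strict inequality, because $p_j(s+s')>p_j(s)+p_j(s')$ for $s,s'\geqslant\Gamma_0$.

Let $\lambda\in\Pi_j\cup\{0\}$, $a=\re\zeta_j(\lambda)$ and $\lambda'=\tau_{jl}\lambda$. By \eqref{gain}, $\re\lambda'\geqslant\Gamma_0$. Since $\re\zeta_l(\lambda')=a\geqslant\kappa$, we have $-\im\lambda'\leqslant p_l(\re\lambda')$. Moreover
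\[
\im\lambda'<a^2<\frac{(2ab_{jl})^2}{4\kappa^2}\leqslant p_l(\re\lambda').
\]
Thus $\lambda'\in\Pi_l$ and $\re\zeta_l(\overline{\lambda'})>\kappa$. This proves that $E_j\subset\Pi_j\cup\{0\}$, and it gives (ii). Finally, adding a non-zero element increases the real part by at least $\Gamma_0$, and applying $\tau_{jl}$ increases it by at least $2\kappa b_*$. This gives the finiteness. \hfill\qedsymbol

Each element of $E_j$ is produced from $0$ by finitely many operations. For a fixed sequence of operations, the result is a real-analytic function of $b\in(0,+\infty)^{N-1}$. We let $\mathcal B$ be the set of all $b$ such that
\begin{itemize}
\item two of these functions take the same value at $b$ without being identically equal, or
\item $\cR_j(k_*-i\,n\cdot b)\,\cT_j(k_*-i\,n\cdot b)=0$ for some $j$ and some non-zero vector $n$ of non-negative integers.
\end{itemize}
By Theorem 1, $\mathcal B$ is a countable union of zero sets of non-zero real-analytic functions. It is therefore meagre and of measure zero, and it is countable if $N=2$.

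Fix $j_0$ with $k_{j_0}=k_*$, and a pair of neighbours that contains $j_0$. A \emph{path} is a sequence $j_0,j_1,\dots,j_m$, $m\geqslant1$, of successive neighbours, which first goes back and forth within this pair and may then move away from it monotonically. Its exponent is $\lambda=\tau_{j_{m-1}j_m}\cdots\tau_{j_0j_1}0\in E_{j_m}$. It satisfies
\[
\zeta_{j_m}(\lambda)=k_*-i(b_{j_0j_1}+\dots+b_{j_{m-1}j_m}).
\]

\begin{st}{Lemma 5}
Let $b\notin\mathcal B$, and let $\lambda$ be the exponent of a path that ends at $j=j_m$. Then $\lambda$ is not of the second or third kind, and $\lambda\notin\tau_{lj}E_l$ if $l$ is a neighbour of $j$ other than $j_{m-1}$.
\end{st}

\textit{Proof.} Any such relation at $b$ holds identically in $b$. So we may assume that the $b_i$ are rationally independent and larger than $\max k_j$. The first claim then follows from Lemma 4 (ii). By the same lemma and by induction on the real part, every element with $\re\zeta=k_*$ is obtained from $0$ using only the maps $\tau$. If $\lambda\in\tau_{lj}E_l$, then $-\im\zeta_j(\lambda)$ is thus a sum of some $b_i$ among which $b_{lj}$ appears. This is impossible, since the path does not use the edge $\{l,j\}$. \hfill\qedsymbol

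\subsection{Formal solution}

An \emph{exponential} is a function $e^{pt+qx}$ with $p,q\in\C$. Its \emph{index} with respect to $R_j$ is
\[
\lambda_j=p+2\beta_jq-i(\omega_j+\beta_j^2),
\]
so that it is a constant multiple of $e^{i\theta_j}e^{\lambda_jt+(q-i\beta_j)y_j}$. It is \emph{free} if it is annihilated by $\Sch$. A \emph{term} is an exponential multiplied by a non-zero polynomial in $(t,x)$. In a series, terms with the same exponential are always grouped. The following facts are immediate.
\begin{itemize}
\item[(F1)] The pair $(\lambda_j,\lambda_{j+1})$ determines the exponential, and $\re\lambda_j-\re\lambda_{j+1}=2b_j\re q$.
\item[(F2)] The index of a product $e_0\,e_1\overline{e_1'}\cdots e_m\overline{e_m'}$ is the sum of the indices, those of the $e_i'$ being conjugated.
\item[(F3)] If $\lambda_j\in E_j$, the exponential is free if and only if $q-i\beta_j=\pm\zeta_j(\lambda_j)$. Suppose that it is free, and let $l$ be a neighbour of $j$. If it decays in space in the direction of $R_l$, then $\lambda_l=\tau_{jl}\lambda_j$. If it grows in that direction and $\lambda_l\in E_l$, then $\lambda_j=\tau_{lj}\lambda_l$.
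\item[(F4)] If an exponential is not free, $\Sch$ is a bijection on the space of its polynomial multiples.
\end{itemize}
Away from the solitons, \eqref{NLS} becomes the following equation for a series $\cG$ of terms:
\begin{equation}\label{formal}
\Sch\cG+\sum_{m\geqslant1}f_m\,\cG^{m+1}\overline\cG^{\,m}=0 .
\end{equation}
In a solution of \eqref{formal}, each term either is annihilated by $\Sch$, and then its exponential is free, or has an exponential which is a product as in (F2) of at least three exponentials of $\cG$.

\begin{st}{Proposition 2}
There are functions $U_{j,\lambda}(t,y)$, for $1\leqslant j\leqslant N$ and $\lambda\in E_j$, with $U_{j,0}=\phi_j$, which are polynomials in $t$ whose coefficients have expansions at $\pm\infty$, and such that the series
\[
\Psi_j=e^{i\theta_j}\sum_{\lambda\in E_j}e^{\lambda t}U_{j,\lambda}(t,y_j)
\]
have the following properties.

(a) Each $\Psi_j$ solves \eqref{NLS} formally, that is, after expanding $h$ around $R_j$ and collecting the powers $e^{\lambda t}$.

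(b) Expanding $\Psi_j$ at $y_j=+\infty$ and $\Psi_{j+1}$ at $y_{j+1}=-\infty$ gives the same series $\cG_j$. The indices $(\lambda_j,\lambda_{j+1})$ of its terms lie in $E_j\times E_{j+1}\setminus\{(0,0)\}$.

(c) All exponents in the expansions of $U_{N,\lambda}$ at $+\infty$ and of $U_{1,\lambda}$ at $-\infty$ have real part at least $\kappa$.
\end{st}

\textit{Proof.} The real parts of the elements of $\bigcup_jE_j$ form a discrete set, and we argue by induction along it. By \eqref{expphi}, the terms of $R_j$ are products of the free exponential $e^{i\theta_j}e^{-k_j|y_j|}$ and of its conjugate. By (F2) and (F3), their indices are as in (b).

Let $\Gamma>0$. Assume that the $U_{j,\lambda}$ with $\re\lambda<\Gamma$ have been constructed and satisfy their equations and (c). Assume also that their expansions have indices as in (b), and that the two expansions in (b) agree on the terms whose indices both have real part less than $\Gamma$.

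The terms of $\cG_j$ with $\min(\re\lambda_j,\re\lambda_{j+1})<\Gamma$ are then defined without ambiguity. They satisfy \eqref{formal}, which is the expansion of (a). Indeed, the equation for one exponential involves, besides that exponential, only exponentials for which $\re\lambda_j$ and $\re\lambda_{j+1}$ are not larger and their sum is strictly smaller. An exponential with indices in $E_j\times E_{j+1}$ and $\re\lambda_j=\re\lambda_{j+1}=\Gamma$ has $\re q=0$, so it is not free. By (F4), equation \eqref{formal} defines the corresponding terms of $\cG_j$.

Now fix $j$. For $\re\lambda=\Gamma$, the equations in (a) read
\begin{equation}\label{hier}
(i\partial_t+i\lambda+\partial_y^2-\omega_j+W_1)U_{j,\lambda}+W_2\overline{U_{j,\bar\lambda}}=Z_\lambda ,
\end{equation}
where $W_1,W_2$ are the potentials of $\phi_j$. The source $Z_\lambda$ is a finite sum of products of at least two known functions $U_{j,\lambda'}$ or $\overline{U_{j,\lambda'}}$ with $\lambda'\neq0$, multiplied by derivatives of $h$ at $\phi_j$.

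Let $e^{i\theta_j}e^{\lambda t}G_\lambda^+(t,y_j)$ be the finite sum of the terms of $\cG_j$ with $\lambda_j=\lambda$ and $\re\lambda_{j+1}\leqslant\Gamma$. By (F1), the last condition selects the terms that do not decay as $y_j\to+\infty$. Define $G^-_\lambda$ in the same way from $\cG_{j-1}$. Put $G_\lambda^+=0$ if $j=N$, and $G_\lambda^-=0$ if $j=1$. We look for
\[
U_{j,\lambda}=\chi(y)G_\lambda^++\chi(-y)G_\lambda^-+\widetilde U_\lambda .
\]
The functions $\widetilde U_\lambda$ must solve \eqref{hier} with new sources, which have expansions. The non-decaying part of these expansions is the left-hand side of \eqref{formal} for the terms we have just subtracted, so it vanishes. At the two outer ends, the sources decay by (c). The new sources are thus in $L^2$.

By Lemma 2, we can solve for the pair $(\widetilde U_\lambda,\overline{\widetilde U_{\bar\lambda}})$ in $H^2$, starting from the highest power of $t$. When $\lambda$ is real, uniqueness shows that the second component is the conjugate of the first. By Lemma 1, $\widetilde U_\lambda$ has expansions. Their exponents have positive real parts, since $\widetilde U_\lambda\in L^2$.

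The terms coming from $\widetilde U_\lambda$ at $+\infty$ therefore have $\re\lambda_{j+1}>\Gamma$, and the two expansions in (b) now agree on all terms whose indices have real parts at most $\Gamma$. Each new term is either free, and then $\lambda_{j+1}=\tau_{j,j+1}\lambda$, or is produced by terms that are already known or have a smaller $\re\lambda_{j+1}$. By induction on $\re\lambda_{j+1}$, we get $\lambda_{j+1}\in E_{j+1}$. The same argument applies at $-\infty$. At the outer ends it gives (c), because $\re\zeta_j\geqslant\kappa$. \hfill\qedsymbol

\subsection{Expansion of the multi-soliton}

Let $x_j=2\beta_jt+\sigma_j$. For $t\ll0$, we write the points of $[x_j,x_{j+1}]$ as $x=\vartheta x_j+(1-\vartheta)x_{j+1}$ with $\vartheta\in[0,1]$. We choose smooth cut-offs $\chi_j$ with $\sum_j\chi_j^2=1$. On $[x_j,x_{j+1}]$, they are fixed functions of $\vartheta$, with $\chi_j=1$ for $\vartheta\geqslant2/3$, $\chi_{j+1}=1$ for $\vartheta\leqslant1/3$, and $\chi_l=0$ for the other indices. We take $\chi_1=1$ for $x\leqslant x_1$ and $\chi_N=1$ for $x\geqslant x_N$. Let $\Psi_j^\Gamma$ be the sum $\Psi_j$ restricted to $\re\lambda\leqslant\Gamma$, and let $\psi_\Gamma=\sum_j\chi_j^2\Psi_j^\Gamma$.

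\begin{st}{Proposition 3}
Proposition 1 holds, and for every $\Gamma>0$, $\|\psi(t)-\psi_\Gamma(t)\|_{H^1}=O(e^{\Gamma t/4})$ as $t\to-\infty$.
\end{st}

\textit{Proof.} We first estimate the error of $\psi_\Gamma$. On $[x_j,x_{j+1}]$, a term of $\cG_j$ and its derivatives are bounded by
\[
C|t|^C\exp\big((\vartheta\re\lambda_j+(1-\vartheta)\re\lambda_{j+1})t\big),
\]
and both real parts are non-negative. Hence, on the support of $\chi_j$, the function $e^{\lambda t}U_{j,\lambda}$ and its derivatives are $O(|t|^Ce^{t\re\lambda/3})$. By (c), there is an additional exponential decay in space outside $[x_1,x_N]$. By (a) and Taylor's formula at a sufficiently high order, $\Psi_j^\Gamma$ solves \eqref{NLS} on this support up to $O(e^{\Gamma t/4})$ in $H^1$.

For $1/3\leqslant\vartheta\leqslant2/3$, property (b) shows that $\Psi_j^\Gamma$ and $\Psi_{j+1}^\Gamma$ both differ by $O(|t|^Ce^{\Gamma t/3})$, with their derivatives, from the sum of the terms of $\cG_j$ with $\re\lambda_j,\re\lambda_{j+1}\leqslant\Gamma$. Therefore
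\[
\|\Sch\psi_\Gamma+h(\psi_\Gamma)\|_{H^1}\leqslant Ce^{\Gamma t/4},\qquad\Big\|\psi_\Gamma-\sum_jR_j\Big\|_{H^1}\leqslant Ce^{ct}.
\]
The map $h$ is Lipschitz on bounded sets of $H^1$. So, for $\Gamma$ large, Duhamel's formula from $-\infty$ is a contraction for the norm $\sup_te^{-\Gamma t/4}\|\psi-\psi_\Gamma\|_{H^1}$. This gives the existence part of Proposition 1.

Now let $\psi$ be any solution as in Proposition 1, let $\Gamma>0$, and let $w=\psi-\psi_\Gamma$. Then
\[
\Sch w+\sum_jh'(R_j)w=\mathcal E,\qquad\|\mathcal E\|_{H^1}\leqslant Ce^{ct}\|w\|_{H^1}+Ce^{\Gamma t/4}.
\]
As in \cite{MM06}, we use the functional
\[
\mathcal H=\|\partial_xw\|^2-\sum_j\langle h'(R_j)w,w\rangle+\sum_j\int\chi_j^2\big((\omega_j+\beta_j^2)|w|^2-2\beta_j\im(\bar w\,\partial_xw)\big).
\]
Let $a\in\R^{4N}$ collect the vectors $a_{\omega_j}(e^{-i\theta_j}w)$, computed in the variable $y_j$. For a single wave, $\mathcal H$ is the conserved form $\mathcal H_{\omega_j}(e^{-i\theta_j}w)$. For $N$ waves, the additional terms contain either a derivative of a cut-off, which is $O(1/|t|)$, or an exponentially small overlap. Applying \eqref{coer} to each $\chi_je^{-i\theta_j}w$, and differentiating $\mathcal H$ and $a$, we obtain for $t\ll0$
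\begin{gather*}
\|w\|_{H^1}^2\leqslant C\mathcal H+C|a|^2,\qquad|\dot{\mathcal H}|\leqslant\frac C{|t|}\|w\|_{H^1}^2+C\|w\|_{H^1}\|\mathcal E\|_{H^1},\\
|\dot a-\mathcal Na|\leqslant Ce^{ct}\|w\|+C\|\mathcal E\|,\qquad\mathcal N^2=0 .
\end{gather*}
Choose $c_0\in(0,\Gamma/4)$ such that $n(t)=\sup_{s\leqslant t}e^{-c_0s}\|w(s)\|_{H^1}$ is finite. Integrating from $-\infty$ gives
\[
n(t)^2\leqslant\frac C{|t|}n(t)^2+Cn(t)e^{(\Gamma/4-c_0)t}+Ce^{2(\Gamma/4-c_0)t}.
\]
Hence $\|w(t)\|_{H^1}\leqslant Ce^{\Gamma t/4}$ for $t\ll0$. The difference of two such solutions thus decays faster than any exponential, and it vanishes by Grönwall's lemma. \hfill\qedsymbol

\subsection{Multiple reflections}

From now on we use the symmetries of \eqref{NLS} to assume that $\beta_N=\sigma_N=\gamma_N=0$. We only prove the first inequality of Theorem 2. The second follows by changing $x$ into $-x$. Let
\[
\cO=\sum P_{\lambda,\mu}(t,x)\,e^{(\lambda+i\omega_N)t-\mu x},\qquad\lambda\in E_N,\quad\re\mu\geqslant\kappa,
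\]
be the expansion of $\Psi_N$ at $x=+\infty$. It solves \eqref{formal}.

\begin{st}{Proposition 4}
If $b\notin\mathcal B$, then $\cO$ has infinitely many terms with $\re\mu=k_*$.
\end{st}

\textit{Proof.} Consider a path that ends at $j=j_m$. Let $\lambda$ be its exponent and $\zeta=\zeta_j(\lambda)$. We prove by induction on $m$ that the expansions of $U_{j,\lambda}$ at $+\infty$ and at $-\infty$ both contain $e^{-\zeta|y|}$ with a non-zero constant coefficient. For $m=0$, with $\lambda=0$, this is \eqref{expphi}.

Let $m\geqslant1$. By symmetry, assume that $j_{m-1}=j+1$. By the induction hypothesis, (b) and (F3), the expansion of $U_{j,\lambda}$ at $+\infty$ contains $e^{\zeta y}$ with a constant coefficient $\alpha\neq0$. By Lemma 5, neither $\lambda$ nor $\bar\lambda$ is a sum of non-zero elements of $E_j$ in a non-trivial way, so $Z_\lambda=Z_{\bar\lambda}=0$ in \eqref{hier}. The coefficient $(A,B)\neq0$ of the highest power of $t$ in $(U_{j,\lambda},\overline{U_{j,\bar\lambda}})$ therefore solves \eqref{sys}. Since $\re\zeta=k_*\leqslant k_j$, we have $\zeta\notin\mathcal D$, and we can decompose $(A,B)$ in the two Jost bases.

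A component on $\tJ_+$ or on $\tJ_+^\vee$ would be a growing free term in $U_{j,\bar\lambda}$. At an outer end, this is excluded by (c). Elsewhere, (b) and (F3) would give $\bar\lambda\in\tau_{lj}E_l$, which is excluded by Lemma 5. In the same way, a component on $J_+^\vee$ is excluded by (c) if $j=1$, and otherwise it would give $\lambda\in\tau_{j-1,j}E_{j-1}$, contrary to Lemma 5.

By Lemma 2, $(A,B)$ is thus a non-zero multiple of $\mathcal J_\zeta$. As the coefficient of $e^{\zeta y}$ in $U_{j,\lambda}$ does not depend on $t$, the highest power of $t$ is $0$, and $(A,B)=\alpha\mathcal J_\zeta$. The coefficients of $e^{-\zeta|y|}$ are then $\alpha\cR_j(\zeta)$ and $\alpha\cT_j(\zeta)$. They are not zero, because $b\notin\mathcal B$. This completes the induction.

There are infinitely many paths that end at $N$, and they have distinct exponents. Each of them gives a term of $\cO$ with $\re\mu=k_*$. \hfill\qedsymbol

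\subsection{Virial estimate}

Assume now that $\psi$ is global and bounded in $H^1$. By Proposition 3, for $t\ll0$ and every $\Gamma$,
\begin{equation}\label{past}
\|\psi(t)\|_{H^1(x>|t|)}\leqslant Ce^{ct},\qquad\|\psi(t)-\Psi_N^\Gamma(t)\|_{L^2(x>0)}\leqslant C_\Gamma e^{\Gamma t/4}.
\end{equation}
We also have
\begin{equation}\label{moment}
\|(x-|t|)_+\psi(t)\|\leqslant Ce^{ct}\quad\text{for }t\ll0,\qquad\|x_+\psi(t)\|\leqslant C(1+|t|)\quad\text{for all }t .
\end{equation}
Indeed, let $\varpi_n=\min((x-|t|)_+,n)$. The local conservation of mass gives $\big|\frac d{dt}\|\varpi_n\psi\|\big|\leqslant3\|\psi\|_{H^1(x>|t|)}$. We integrate from $-\infty$ and let $n\to+\infty$.

In sections 3.5 to 3.7, we study the consequences of the following assumption: for some $V_0\geqslant1$,
\begin{equation}\label{NR}
\liminf_{t\to+\infty}\|\psi(t)\|_{L^2(x>V_0t)}=0 .
\end{equation}
We write $m(t,X)=\int_X^{+\infty}|\psi(t)|^2$. The virial identity has no sign, because the non-linearity may be focusing. The next lemma, which does not use \eqref{NR}, gets around this by moving the cut to a place where there is little mass.

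\begin{st}{Lemma 6}
Let $\ell$ be an affine function, and let $I$ be an interval of length at most $T$, with $T\geqslant1$. Assume that $m(t,\ell(t)-5T^{2/3})\leqslant m_0$ on $I$. Then $t\mapsto\int(x-\ell(t))_+|\psi(t)|^2dx$ differs on $I$ from a convex function by at most $Cm_0T^{2/3}$. The constant only depends on $f$ and on the $L^2$ and $L^\infty$ norms of $\psi$.
\end{st}

\textit{Proof.} By Galilean invariance, we take $\ell=0$. We may assume that $0<m_0\leqslant\|\psi\|^2$. Put $r=T^{1/3}$ and $D=T^{2/3}/m_0$. Let $\eta\in\mathscr C_c^\infty(-1,1)$ be real and even, with $\int\eta^2=1$, and let $\eta_r=r^{-1/2}\eta(\cdot/r)$. Define
\[
\Phi(t,y)=\int(\eta_r^2*x_+)(x-y)\,|\psi(t,x)|^2dx,\qquad\Theta(t)=\max_{|y|\leqslant4T^{2/3}}\Big(\Phi(t,y)-\frac{y^2}{2D}\Big).
\]
On this range of $y$ we have $-m_0\leqslant\partial_y\Phi\leqslant0$. Hence the maximum is attained at some $y_*\in[-T^{2/3},0]$, and $\Theta(t)$ differs from $\int x_+|\psi(t)|^2$ by at most $Cm_0T^{2/3}$. Comparing with the points $y_*\pm3r$ gives
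\[
\Phi(t,y_*+3r)+\Phi(t,y_*-3r)-2\Phi(t,y_*)\leqslant9r^2/D .
\]
The left-hand side is at least $rm_*$, where $m_*=\int_{|x-y_*|\leqslant r}|\psi(t)|^2$. So $m_*\leqslant9r/D$.

With $\eta_r$ centred at $y_*$, and $P(s)=sf(s)-F(s)=O(s^2)$, the virial identity reads
\[
\partial_t^2\Phi(t,y_*)=\int\eta_r^2\big(4|\partial_x\psi|^2-2P(|\psi|^2)\big)-\int(\eta_r^2)''|\psi|^2 .
\]
We have $\int\eta_r^2|\psi|^4\leqslant m_*\|\eta_r\psi\|_{L^\infty}^2\leqslant m_*\|\eta_r\psi\|\,\|\partial_x(\eta_r\psi)\|$. By Young's inequality,
\[
\partial_t^2\Phi(t,y_*)\geqslant-C\Big(\frac{m_*}{r^3}+\frac{m_*^3}r\Big)\geqslant-C_0m_0T^{-4/3}.
\]
At each time, the continuous function $\Theta$ is thus touched from below by a $\mathscr C^2$ function whose second derivative at that time is at least $-C_0m_0T^{-4/3}$. It follows that $\Theta+C_0m_0T^{-4/3}(t-\inf I)^2/2$ is convex. \hfill\qedsymbol

\begin{st}{Lemma 7}
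Assume \eqref{NR}. For every $K\geqslant0$ there are $V\geqslant V_0$ and $C$ such that $m(t,X)\leqslant CX^{-K}$ whenever $X\geqslant\max(1,V|t|)$.
\end{st}

\textit{Proof.} This is clear for $K=0$. We assume it for $K$ and $V$, and we prove it for $K+1/3$ and $21V$. Let $T$ be large. For $s=t+3T\geqslant T$, set
\[
\varphi(s)=\int(x-5Vs)_+|\psi(t,x)|^2dx .
\]
We have $|t|\leqslant3s$. By Lemma 6, on any interval $[S,16S]$ with $S\geqslant T$, the function $\varphi$ differs from a convex function by $O(S^{2/3-K})$.

Let $T=s_0<s_1<\dots<s_n$, with all ratios $s_{i+1}/s_i$ in $[2,4]$. The slopes $d_i=\frac{\varphi(s_{i+1})-\varphi(s_i)}{s_{i+1}-s_i}$ then satisfy
\[
d_{i-1}\leqslant d_i+Cs_i^{-1/3-K},\qquad d_{n-1}\leqslant2\varphi(s_n)/s_n .
\]
By \eqref{NR}, \eqref{moment} and the Cauchy-Schwarz inequality, $\varphi(s)/s\to0$ along a sequence $s\to+\infty$. We can choose $s_1$ freely in $[2T,4T]$, and then take $s_n$ arbitrarily far along this sequence. Hence $d_0\leqslant CT^{-1/3-K}$.

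Since $\varphi(T)\leqslant Ce^{-cT}$ by \eqref{past} and \eqref{moment}, we get $\varphi\leqslant CT^{2/3-K}$ on $[2T,4T]$. This yields $m(t,21VT)\leqslant CT^{-1/3-K}$ for $|t|\leqslant T$. \hfill\qedsymbol

\subsection{Exponential decay}

The next lemma is linear. It controls the slow waves from the past and the fast waves from the future.

\begin{st}{Lemma 8}
Let $V\geqslant0$, and let $\Omega_t=(X+V(t-t_1),+\infty)$ for $t\geqslant t_1$. Let $\Sch w=G$ in the union of these half-lines. Assume that $\|w(t)\|_{H^1(\Omega_t)}\leqslant M$ and that $\|w(t)\|_{L^2(\Omega_t)}\to0$ as $t\to+\infty$. If $\delta,D>0$ and $\delta D\geqslant24$, then for all $t\geqslant t_1$,
\[
\|w(t)\|_{L^2(x>X+1+D+(V+5\delta)(t-t_1))}\leqslant\|w(t_1)\|_{L^2(\Omega_{t_1})}+2\int_{t_1}^{+\infty}\|G\|_{L^2(\Omega_s)}\,ds+C(1+V)MD^{3/2}e^{-\delta D/6},
\]
where $C$ is universal.
\end{st}

\textit{Proof.} After a Galilean transform and translations, we have $V=X=t_1=0$, and $M$ is replaced by $(1+V)M$. The function $\widetilde w=\chi w$ satisfies $\Sch\widetilde w=\chi G+H$, where $H(t)$ is supported in $[0,1]$ and $\|H(t)\|_{L^1}\leqslant CM$.

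Let $n=\lfloor\delta D/6\rfloor\geqslant4$. Let $\pi_+$ be the convolution of $\mathbf 1_{[\delta,+\infty)}$ with $n$ copies of $\frac n\delta\mathbf 1_{[0,\delta/n]}$, and let $\pi_-=1-\pi_+$. Then $\pi_+=0$ for $\xi\leqslant\delta$, $\pi_-=0$ for $\xi\geqslant2\delta$, and $\|\pi_\pm^{(n)}\|_{L^1}\leqslant\delta(2n/\delta)^n$. We view $\pi_\pm$ as Fourier multipliers. We write Duhamel's formula for $\pi_-\widetilde w$ from the time $0$, and for $\pi_+\widetilde w$ from the time $+\infty$. The initial data and $\chi G$ give the first two terms of the bound.

It remains to estimate the contribution of $H$. It involves the kernels
\[
K_\pm(s,z)=\frac1{2\pi}\int\pi_\pm(\xi)e^{i\xi z-i\xi^2s}d\xi,
\]
with $s\leqslant0$ for $K_+$, and $0\leqslant s\leqslant t$ for $K_-$. Put $d_+=z+2\delta|s|$ and $d_-=z-4\delta s$. We express $\pi_\pm$ in terms of $\pi_\pm^{(n)}$ by Taylor's formula. Then $K_\pm$ is an average, with weight $\pi_\pm^{(n)}(\xi')$, of the oscillatory integrals of
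\[
\frac{(\xi-\xi')^{n-1}}{(n-1)!}\,e^{i\xi z-i\xi^2s}
\]
over the half-lines $\pm(\xi-\xi')\geqslant0$. If $d_\pm>0$, we can rotate such a half-line to $\xi'+i\R_+$, because in the quadrant it sweeps,
\[
|e^{i\xi z-i\xi^2s}|=e^{-\im\xi\,(z-2s\re\xi)}\leqslant e^{-d_\pm\im\xi}.
\]
The integral is then bounded by $d_\pm^{-n}$. For $d_\pm\geqslant D$, we obtain
\[
|K_\pm(s,z)|\leqslant\delta\Big(\frac{2n}{\delta d_\pm}\Big)^n\leqslant C\delta e^{-\delta D/6}\Big(\frac D{d_\pm}\Big)^3 .
\]
For $x>1+D+5\delta t$, we have $z\geqslant x-1$. Thus $d_+\geqslant x-1+2\delta|s|$, and $d_-\geqslant x-1-4\delta t\geqslant D+\delta t$. Integrating in $s$, the contribution of $H$ at the point $x$ is at most $CMe^{-\delta D/6}D^3(x-1-4\delta t)^{-2}$. We conclude by taking the $L^2$ norm in $x$. \hfill\qedsymbol

\begin{st}{Lemma 9}
Assume \eqref{NR}. There are $V$ and $c>0$ such that $m(t,X)\leqslant Ce^{-cX}$ whenever $X\geqslant V|t|$.
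\end{st}

\textit{Proof.} Let $V$ be given by Lemma 7 with $K=8$. Let $T$ be large and put $s=t+2T$. For $v\in[V,V+1]$, define
\[
n(v)=\sup_{s\geqslant T}\|\psi(t)\|_{L^2(x>vs)} .
\]
Since $|t|\leqslant s$, we have $\|\psi(t)\|_{L^2(x>vs)}\leqslant Cs^{-4}$, and in particular $n(V)\leqslant e^{-1}$. By the Sobolev inequality on a half-line and the $H^1$ bound,
\[
\|h(\psi(t))\|_{L^2(x>vs)}\leqslant C\|\psi(t)\|_{L^2(x>vs)}^2\leqslant Cs^{-2}n(v)^{3/2}.
\]
We apply Lemma 8 with $t_1=-T$, $X=vT$, the speed $v$, and $D=\delta T$, where $T^{-1/3}\leqslant\delta\leqslant1$. With \eqref{past}, this gives
\[
n(v+5\delta)\leqslant Ce^{-cT}+CT^{-1}n(v)^{3/2}+CT^{3/2}e^{-\delta^2T/6}\leqslant\max\big(n(v)^{3/2},e^{-c_1\delta^2T}\big),
\]
for some $c_1>0$ and all large $T$.

Let $\alpha_i=(3/2)^i$ and $\delta_i=\max\big(T^{-1/3},(\alpha_i/(c_1T))^{1/2}\big)$. Let $v_0=V$ and $v_i=v_{i-1}+5\delta_i$. As long as $\alpha_i\leqslant c_2T$, we have
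\[
v_i-V\leqslant CT^{-1/3}\log T+C(c_2/c_1)^{1/2}\leqslant1,
\]
provided $c_2$ is small. By induction, $n(v_i)\leqslant e^{-\alpha_i}$. Hence $n(V+1)\leqslant e^{-2c_2T/3}$, which bounds $m(t,3(V+1)T)$ for $|t|\leqslant T$. \hfill\qedsymbol

\subsection{Finiteness property and conclusion}

\begin{st}{Proposition 5}
Assume \eqref{NR}. For every $a$, the series $\cO$ has only finitely many terms with $\re\mu\leqslant a$.
\end{st}

\textit{Proof.} We say that a function $w$ \emph{has rate} $a$ if, for every $a'<a$, there are $V$ and $C$ such that
\[
\|w(t)\|_{L^2(x>X)}\leqslant Ce^{-a'X}\qquad\text{whenever }X\geqslant\max(1,V|t|).
\]
A term of $\cO$ has rate $\re\mu$. By Lemma 9 and the Sobolev inequality, there is $\nu\in(0,\kappa)$ such that $|\psi|\leqslant Ce^{-\nu x}$ in some cone $x\geqslant V|t|$.

Suppose that the statement is false. Let $a_*\geqslant\kappa$ be the infimum of those $a$ for which it fails, and put $a_0=a_*-\nu$ and $a_1=a_*+\nu$.

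\textit{Step 1: subtracting the leading terms.} Let $\psi^0$ be the sum of the terms of $\cO$ with $\re\mu\leqslant a_0$, and of the terms with $\re\mu\leqslant a_1$ that are not annihilated by $\Sch$. This sum is finite. Indeed, by \eqref{formal}, the exponential of a term of the second type is a product of at least three and at most $a_1/\kappa$ exponentials of $\cO$, each with $\re\mu\leqslant a_1-2\kappa<a_0$.

For the same reason, the non-linear part of \eqref{formal} has the same terms with $\re\mu\leqslant a_1$ for $\psi^0$ as for $\cO$. By Taylor's formula, $\Sch\psi^0+h(\psi^0)$ has rate $a_1$. In some cone, $|\psi^0|+|\partial_x\psi^0|\leqslant Ce^{-\nu x}$.

Let $w=\psi-\psi^0$ and $G=\Sch w$. The function $w$ has rate $\nu$. Since $|h(\psi)-h(\psi^0)|\leqslant Ce^{-2\nu x}|w|$ in a cone,
\begin{equation}\label{boot}
\text{if $w$ has rate $a$, then $G$ has rate $\min(a+2\nu,a_1)$.}
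\end{equation}
From now on, $\Gamma$ is larger than $\re\lambda$ for all the terms of $\psi^0$. Then, for $t\ll0$ and $x\geqslant0$,
\begin{equation}\label{tail}
|\Psi_N^\Gamma-\psi^0|\leqslant C_\Gamma|t|^{C_\Gamma}e^{-a_0x}.
\end{equation}

\textit{Step 2: $w$ has rate $a_0$, and $G$ has rate $a_1$.} Assume that $G$ has rate $a\leqslant a_0$. Let $0<a'<a$ and $\eta>0$. Let $V$ be such that, in the cone $x\geqslant V|t|$, the function $G$ satisfies its bound with $a'$, and $w$ is bounded in $H^1$ and decays exponentially. Put $\delta=7a/\eta$, and choose $\varepsilon>0$ with $\varepsilon V\leqslant1$ and $2(V+5\delta)\varepsilon\leqslant\eta$.

By \eqref{past} and \eqref{tail} with $\Gamma\geqslant4a_0/\varepsilon$, we have $\|w(-\varepsilon X)\|_{L^2(x>X)}\leqslant Ce^{-a'X}$ for large $X$. Lemma 8 with $t_1=-\varepsilon X$ and $D=\eta X$ then gives
\[
\|w(t)\|_{L^2(x>(1+3\eta)X)}\leqslant Ce^{-a'X}\qquad\text{for }|t|\leqslant\varepsilon X .
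\]
Since $\eta$ and $a'$ are arbitrary, $w$ has rate $a$. Combining this with \eqref{boot} finitely many times proves the claim.

\textit{Step 3: the Laplace transform has no pole at high frequency.} Fix $a_0'\in(0,a_0)$ and $a_1'\in(a_*,a_1)$. Let $V\geqslant1$ be such that, in the cone $x\geqslant V|t|$, the function $w$ is bounded in $H^1$, and $w$ and $G$ satisfy their bounds with $a_0'$ and $a_1'$ respectively. Put
\[
\ell(t)=V\sqrt{1+t^2},\qquad u=\chi(x-\ell(t))\,w,\qquad H=\Sch u .
\]
Then $H-\chi(x-\ell)G$ is supported in $[\ell,\ell+1]$ and bounded in $L^2$. We write $\widehat u(t,\zeta)=\int u(t,x)e^{\zeta x}dx$. The functions $\widehat u$ and $\widehat H$ are holomorphic for $0<\re\zeta<a_0'$ and for $0<\re\zeta<a_1'$ respectively. They are $O(e^{\ell(t)\re\zeta})$, locally uniformly in $\zeta$. Moreover
\[
\partial_t\big(e^{-i\zeta^2t}\widehat u\big)=-ie^{-i\zeta^2t}\widehat H,\qquad|e^{-i\zeta^2t}|=e^{2t\re\zeta\im\zeta}.
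\]
If $\im\zeta<-V$, we can integrate up to $+\infty$ and obtain
\[
\widehat u(t,\zeta)=i\int_t^{+\infty}e^{i\zeta^2(t-s)}\widehat H(s,\zeta)\,ds .
\]
The right-hand side is holomorphic in the half-strip $\Sigma=\{0<\re\zeta<a_1',\ \im\zeta<-V\}$. So $\widehat u(t,\cdot)$ extends holomorphically to $\Sigma$. On each compact subset of $\Sigma$, it is $O(e^{C_1|t|})$ as $t\to-\infty$, for some $C_1$.

\textit{Step 4: contradiction.} The series $\cO-\psi^0$ has infinitely many terms with $\re\mu<a_1'$, and they are all annihilated by $\Sch$. Their exponents $\mu=\zeta_N(\lambda)$ are therefore distinct, and they satisfy $-2\re\mu\im\mu=\re\lambda\to+\infty$. Hence one of these terms, say $P(t,x)e^{i\mu_0^2t-\mu_0x}$, has $\mu_0\in\Sigma$. Let $P_d(t)x^d$ be the leading part of $P$ in $x$.

Fix a connected open set $\Sigma_0\Subset\Sigma$ which contains $\mu_0$ and a closed disc $\Delta\subset\{\re\zeta<a_0'/4\}$. For $\Gamma$ large and $t\ll0$, write
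\[
u=u_\Gamma+z_\Gamma,\qquad u_\Gamma=\chi(x-\ell)(\Psi_N^\Gamma-\psi^0),\qquad z_\Gamma=\chi(x-\ell)(\psi-\Psi_N^\Gamma).
\]
Since the $U_{N,\lambda}$ have expansions, $\widehat u_\Gamma(t,\cdot)$ is meromorphic for $\re\zeta<a_1'$. Its poles lie in a finite set independent of $t$. At $\mu_0$, its leading singularity is $d!\,P_d(t)e^{i\mu_0^2t}(\mu_0-\zeta)^{-d-1}$. Let $p_\Gamma$ be a polynomial, independent of $t$, which cancels all the poles and vanishes at $\mu_0$ exactly to the order $d+1$. By Step 3, the function
\[
\mathcal Z(t,\zeta)=p_\Gamma(\zeta)\big(\widehat u-\widehat u_\Gamma\big)(t,\zeta)
\]
is holomorphic in $\Sigma$, and
\begin{equation}\label{res}
\mathcal Z(t,\mu_0)=c_\Gamma P_d(t)e^{i\mu_0^2t},\qquad c_\Gamma\neq0 .
\end{equation}
On $\Sigma_0$ we have $|\mathcal Z|\leqslant C_\Gamma e^{C_2|t|}$, where $C_2$ does not depend on $\Gamma$. Indeed, the coefficients of $\Psi_N^\Gamma-\psi^0$ grow at most polynomially as $t\to-\infty$, and the cut-off costs at most a factor $e^{a_1'\ell(t)}$ times a power of $\ell(t)$.

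On $\Delta$ we have $\mathcal Z=p_\Gamma\widehat z_\Gamma$. By \eqref{past}, \eqref{tail} and Step 2,
\[
|\widehat z_\Gamma|\leqslant C\|e^{a_0'x/3}z_\Gamma\|\leqslant C\|z_\Gamma\|^{1/2}\|e^{2a_0'x/3}z_\Gamma\|^{1/2}\leqslant C_\Gamma e^{\Gamma t/9}\qquad\text{on }\Delta .
\]
The two-constants theorem gives $\vartheta\in(0,1]$, which only depends on $\Sigma_0$, $\Delta$ and $\mu_0$, such that
\[
|\mathcal Z(t,\mu_0)|\leqslant C_\Gamma e^{(\vartheta\Gamma/9-C_2)t}\qquad\text{as }t\to-\infty .
\]
For $\Gamma$ large, this contradicts \eqref{res}. \hfill\qedsymbol

\textit{Proof of Theorem 2.} Let $b\notin\mathcal B$. If the first inequality failed for some $V$, then \eqref{NR} would hold, and Propositions 4 and 5 would contradict each other. The second inequality follows by symmetry. \hfill\qedsymbol

\textit{Proof of Corollary 1.} A solution that converges in $H^1$ to a finite sum of solitary waves is global and bounded, so it is enough to prove the second statement. Suppose that such a sequence $t_n$ exists. After extraction, each $x_{l,n}/t_n$ has a limit in $[-\infty,+\infty]$. Let $V>0$ exceed all the finite limits. For every $V'>V$, the mass of $\psi(t_n)$ in $(Vt_n,V't_n)$ then tends to $0$. By \eqref{moment}, the mass beyond $V't_n$ is at most $C/V'^2$. Hence $m(t_n,Vt_n)\to0$, contrary to Theorem 2. \hfill\qedsymbol

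\textit{Proof of Corollary 2.} If $f$ is analytic and not linear, it satisfies $(H_1)$. By Corollary 1, the collision can then be elastic only for countably many values of $b$. If $f$ is linear, the existence of $\phi_{\omega_1}$ forces $f_1>0$, and all collisions are elastic by \cite{ZS}. \hfill\qedsymbol

\end{document}
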